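# The Payne–Pólya–Weinberger sum conjecture in dimensions two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Payne, Pólya and Weinberger conjectured in 1956 that the disk maximizes the Dirichlet eigenvalue ratio $(\lambda_2+\lambda_3)/\lambda_1$ among planar domains. We prove this conjecture and its three-dimensional analogue, and we determine the cases of equality. No regularity, symmetry or closeness to a ball is assumed.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$ be a bounded domain, that is, a bounded connected open set. Let $0<\lambda_1<\lambda_2\le\lambda_3\le\cdots$ be its Dirichlet eigenvalues. Write $j_{\nu,s}$ for the $s$-th positive zero of $J_\nu$, and put
$$\alpha=j_{d/2-1,1}^2,\qquad \beta=j_{d/2,1}^2,\qquad \gamma=\beta-\alpha,\qquad R=\beta/\alpha .$$
The unit ball has $\lambda_1=\alpha$ and $\lambda_2=\dots=\lambda_{d+1}=\beta$.

**Theorem.** *Let $d\in\{2,3\}$. Every bounded domain $\Omega\subset\mathbb R^d$ satisfies*
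$$\frac{\lambda_2+\dots+\lambda_{d+1}}{\lambda_1}\le dR=\begin{cases}5.0774\ldots,&d=2,\\ 6.1372\ldots,&d=3.\end{cases}\tag{1}$$
*Equality holds if and only if $\Omega$ is a ball, possibly with a set of capacity zero removed.*

By Jensen's inequality, it follows that $\sum_{i=1}^d\Phi(\lambda_{i+1}/\lambda_1)\le d\,\Phi(R)$ for every increasing concave function $\Phi$ on $(1,\infty)$. In particular, the ball maximizes $\lambda_2\cdots\lambda_{d+1}/\lambda_1^d$ in these dimensions.

Inequality (1) is also conjectured for $d\ge4$. We do not prove that case.

### Previous results

Payne, Pólya and Weinberger [PPW] conjectured the planar case of (1) and proved the bound $6$. This was lowered to $3+\sqrt7$ by Brands [Br], to $5.622$ by Hile and Protter [HP], and to $(15+\sqrt{345})/6$ by Marcellini [Ma]. To our knowledge, the best previous constant is $5.3507$, due to Chen and Zheng [CZ].

In dimension $d$, Ashbaugh and Benguria [AB2] bounded the left side of (1) by $d+3+\lambda_1/\lambda_2$, and Cheng and Qi [CQ] refined this. Neither bound is attained by the ball. The conjecture is discussed in [As] and is recorded as open in [MSZ, §7].

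Several related sharp inequalities are known.

- Ashbaugh and Benguria [AB1] proved $\lambda_2/\lambda_1\le R$.
- Li, Tang and Zhang [LTZ] proved the sharp bound for the harmonic mean of the gaps $\lambda_{i+1}-\lambda_1$, $1\le i\le d$.
- Huang, Song, Zhou and Zou [HSZZ] proved $\lambda_{m+1}/\lambda_m\le R$ for all $m$ in the plane.

Inequality (1) bounds the arithmetic mean of the gaps, so it strengthens the first two results for $d=2,3$. The only eigenvalue inequality that we quote in the proof is the following theorem of Ashbaugh and Benguria [AB3]: every bounded domain satisfies
$$\lambda_4\le R\,\lambda_2 .\tag{2}$$

### Method

Our method resembles the approach of Dai and Zhao [DZ] to a different problem, the local minimality of the ball for $\lambda_{d+1}$ at fixed volume. They treat the cluster $\lambda_2,\dots,\lambda_{d+1}$ as a matrix. At first order, only ellipsoidal deformations split the cluster, and the splitting is traceless. The trace is therefore decided by a second-order term, provided the remainder is controlled uniformly.

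We obtain a global inequality by deforming the trial functions instead of the domain. To a traceless splitting $(e_1,\dots,e_d)$ of the cluster we attach an ellipsoid, $d$ trial functions and a vector field. In the resulting energy inequality, the terms of order zero and one in $e$ cancel pointwise. What remains is bounded below by a positive combination of the numbers $e_i^2/(1+e_i)$. This holds for all splittings that a counterexample could have.

For $e=0$, our inequality reduces inside the ball to an energy identity of Song and Zhang [SZ, Proposition 3.2], which extends an estimate in [LTZ]. The underlying Bessel quotient comes from [AB1]. Expansions in $1-|x|^2$, which we use for the estimates, also appear in [HSZZ].

## 2. Functions of one variable

We fix the following constants. The values of $\alpha$ and $\beta$ are rounded to nine decimals.

| $d$ | $\alpha$ | $\beta$ | $b$ | $c$ | $\delta$ | $K$ | $\Gamma_*$ |
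|---|---|---|---|---|---|---|---|
| 2 | 5.783185963 | 14.681970642 | 1/10 | 1/2 | 1/100 | 3.2 | 2.5 |
| 3 | 9.869604401 | 20.190728556 | 1/8 | 7/10 | 1/60 | 6.3 | 2.02 |

In this section $z\in[0,1]$ and $t=1-z$. A prime always denotes $d/dz$.

For $(N,\Lambda)=(d,\alpha)$ or $(d+2,\beta)$, put $\nu=N/2-1$. Let $Y(z)$ be the multiple of $t^{-\nu/2}J_\nu(\sqrt{\Lambda t})$ with $Y'(0)=1$. Bessel's equation and the product formula for $J_\nu$ give
$$4tY''-2NY'+\Lambda Y=0,\qquad Y=z\widetilde Y,\qquad \widetilde Y=\prod_{s\ge2}\Big(1+\frac{\Lambda z}{j_{\nu,s}^2-\Lambda}\Big).\tag{3}$$
We call this function $U$ in the first case and $V$ in the second. Thus $U(1-|x|^2)$ and $x_iV(1-|x|^2)$ are the first $d+1$ eigenfunctions of the unit ball.

Define
$$p=\frac{V^2}{U^2},\qquad \ell=\frac{p'}p,\qquad q=\frac{2U'}U,\qquad m=U^2-tV^2,$$
$$w=\frac m{U^2}=1-tp,\qquad \zeta=\frac{m'}{U^2}=w'+qw .$$
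We also need two correctors, $\xi$ and $\chi$:
$$\Xi=\frac d2V^2-\frac12\int_0^z\big[(\alpha+c)V^2+b\gamma U^2+4UU''\big],\tag{4}$$
$$\xi=\frac1{U^2}\Big(\Xi-\frac b2\int_0^z t\ell^2U^2\Big),\qquad \chi=\delta tz^2 .\tag{5}$$

By (3), $Y=z+\frac N4z^2+O(z^3)$. Hence $m=O(z^4)$, $\Xi=O(z^3)$ and $p(0)=1$. It follows that $w,\zeta,\xi,\chi$ are smooth on $[0,1]$ and vanish at $z=0$.

**Lemma 1.** *The function $F=-2\zeta'-wq^2+2p'-t\ell^2p+\gamma p$ satisfies*
$$tF=\alpha w-d(\zeta-p),\tag{6}$$
$$F=2(\xi'+q\xi)+cp+b\gamma+bt\ell^2.\tag{7}$$

*Proof.* We have
$$U^2\zeta'=m''-qm',\qquad U^2p'=2VV'-qV^2,\qquad U^2\ell^2p=(2V'-qV)^2 .$$
Substitute these into $U^2F$, and use $m=U^2-tV^2$ and $qU=2U'$. All terms containing $q$, $U'$ or $V'^2$ cancel. With (3), this leaves
$$U^2F=-4UU''+V(4tV''-4V'+\gamma V)=-4UU''+2dVV'-\alpha V^2 .\tag{8}$$
Multiplying by $t$ and using (3) for $U$, we obtain $tU^2F=\alpha m-d(m'-V^2)$. This is (6).

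By (4), (5) and (8), $2(U^2\xi)'=U^2(F-cp-b\gamma-bt\ell^2)$. This is (7). ∎

The next lemma is proved in Section 5.

**Lemma 2.** *For $0<z\le1$ we have $p\ge1$ and $w>0$. If also $-K\le k<1$, then*
$$\Theta(z,k):=bc-\frac{b^2t\ell^2}{p-bk}+\delta z^2-2(\chi'+q\chi)-\frac{(\xi+k\chi)^2}{w}>0 .$$

## 3. Trial functions for a split cluster

Let $\Gamma_1,\dots,\Gamma_d$ be real numbers with
$$\sum_i\Gamma_i=d\gamma,\qquad \Gamma_i\ge\Gamma_* .\tag{9}$$
Put
$$n_i=\frac{\Gamma_i-c}{\gamma-c}>0,\qquad e_i=n_i-1,\qquad k_i=\frac{e_i}{n_i}=1-\frac1{n_i}.$$
Then
$$\sum_ie_i=0,\qquad \Gamma_i=\gamma n_i-ce_i,\qquad e_ik_i=\frac{e_i^2}{1+e_i}\ge0,\qquad -K\le k_i<1 .$$
The lower bound on $k_i$ holds because $(\gamma-c)/(\Gamma_*-c)<K+1$.

For $x\in\mathbb R^d$, set
$$\omega_i=n_ix_i^2,\qquad t=\sum_i\omega_i,\qquad z=1-t,\qquad E=\{x:t<1\}.$$
On the ellipsoid $E$, we regard the functions of Section 2 as functions of $x$. Define trial functions $P_i$ and a vector field $Z$ on $E$ by
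$$P_i=\sqrt{n_ip-be_i}\;x_i,\qquad Z_i=(n_i\zeta+e_i\xi+e_ik_i\chi)\,x_i .$$
The radicand equals $n_i(p-bk_i)$ and is positive. Outside $E$, put
$$P_i=\sqrt{n_i-be_i}\;x_i,\qquad Z=0,\qquad w=0 .$$
Then $P_i$, $Z$ and $w$ are Lipschitz on $\mathbb R^d$.

**Proposition 3.** *Suppose that $\lambda_1(\Omega)=\alpha$, with first eigenfunction $u>0$. Then*
$$\sum_i\int_\Omega u^2\big(|\nabla P_i|^2-\Gamma_iP_i^2\big)\le0 .\tag{10}$$
*If equality holds, then every $e_i$ is zero and $\Omega$ is contained in the unit ball.*

*Proof.* **Step 1: reduction to a pointwise inequality.** Test the eigenvalue equation with $wu$, and add the identity $\int_\Omega\operatorname{div}(u^2Z)=0$. Both steps are valid for $u\in H_0^1(\Omega)$. We get
$$0=\int_\Omega \Big[w|\nabla u|^2+2u\nabla u\cdot\big(Z+\tfrac12\nabla w\big)+u^2(\operatorname{div}Z-\alpha w)\Big].$$
The integrand vanishes almost everywhere outside $E$. Completing the square inside $E$ gives $\int_\Omega u^2W\le0$, where
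$$W=\operatorname{div}Z-\frac{|Z+\frac12\nabla w|^2}{w}-\alpha w\quad\text{in }E,\qquad W=0\quad\text{outside }E.$$
The left side of (10) is therefore at most $-\int_\Omega u^2\mathcal D$, where
$$\mathcal D=W+\sum_i\big(\Gamma_iP_i^2-|\nabla P_i|^2\big).$$
We show that $\mathcal D\ge0$ almost everywhere.

**Step 2: outside $\overline E$.** Here $\mathcal D=\sum_i\omega_i\Gamma_i(1-bk_i)-d$. By the Cauchy–Schwarz inequality,
$$\Gamma_i(1-bk_i)=\big((\gamma-c)n_i+c\big)\Big(\frac b{n_i}+1-b\Big)\ge\Big(\sqrt{b(\gamma-c)}+\sqrt{c(1-b)}\Big)^2 .$$
The right side exceeds $2.5$ for $d=2$ and $3.5$ for $d=3$. Since $\sum_i\omega_i>1$, we have $\mathcal D>0$.

**Step 3: inside $E$.** Since $\partial_iz=-2n_ix_i$ and $\zeta-w'=qw$, the $i$-th component of $Z+\frac12\nabla w$ is $\big(n_iqw+e_i(\xi+k_i\chi)\big)x_i$. Therefore
$$\operatorname{div}Z=d\zeta+\chi\sum_ie_ik_i-2\sum_i\omega_i\big[n_i\zeta'+e_i\xi'+e_ik_i\chi'\big],\tag{11}$$
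$$\frac{|Z+\frac12\nabla w|^2}w=\sum_i\omega_i\Big[n_iwq^2+2e_iq\xi+e_ik_i\Big(2q\chi+\frac{(\xi+k_i\chi)^2}w\Big)\Big].\tag{12}$$
Since $P_i^2=\omega_i(p-bk_i)$, we also have
$$\sum_i\Gamma_iP_i^2=\sum_i\omega_i\big[n_i\gamma p-e_i(cp+b\gamma)+e_ik_i\,bc\big].\tag{13}$$

Differentiating $P_i$ gives
$$\sum_i|\nabla P_i|^2=dp-2p'\sum_in_i\omega_i+p'^2\Big(\sum_in_i\omega_i\Big)\Big(\sum_i\frac{\omega_i}{p-bk_i}\Big).$$
The quantity $1/(p-bk_i)$ increases with $n_i$. By Chebyshev's sum inequality with weights $\omega_i$, the product of the last two sums is at most $t\sum_i\omega_in_i/(p-bk_i)$. Moreover, $p'=\ell p$ and
$$\frac{n_ip^2}{p-bk_i}=n_ip+be_i+e_ik_i\frac{b^2}{p-bk_i}.$$
Hence
$$\sum_i|\nabla P_i|^2\le dp+\sum_i\omega_i\Big[n_i(t\ell^2p-2p')+e_i\,bt\ell^2+e_ik_i\frac{b^2t\ell^2}{p-bk_i}\Big].\tag{14}$$

Insert (11)–(14) into $\mathcal D$. The coefficient of $n_i\omega_i$ is $F$. The coefficient of $e_i\omega_i$ is $-F$, by (7). Since $n_i-e_i=1$, these terms sum to $tF$. By (6), this cancels $d\zeta-dp-\alpha w$.

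Only the terms containing $e_ik_i$ remain. Using $\chi=\delta tz^2\ge\delta\omega_iz^2$, we obtain
$$\mathcal D\ge\sum_i\frac{e_i^2}{1+e_i}\,\omega_i\,\Theta(z,k_i)\ge0\tag{15}$$
by Lemma 2. This proves (10).

**Step 4: equality.** Equality in (10) forces $\mathcal D=0$ almost everywhere in $\Omega$. Since $\Omega$ is open, Step 2 gives $\Omega\subset E$. Then (15) and Lemma 2 give $e_i=0$ for all $i$, so $E$ is the unit ball. ∎

## 4. Proof of the theorem

Let $u_1>0,u_2,u_3,\dots$ be real orthonormal eigenfunctions of $\Omega$. We first choose coordinates in which the trial functions are admissible. The argument is a variant of the centering argument of [We] and the rotation argument of [AB4].

**Lemma 4.** *After a rigid motion of $\Omega$, we have $\int_\Omega P_iu_1u_j=0$ for all $1\le j\le i\le d$.*

*Proof.* On the manifold $M=O(d)\times\mathbb R^d$, define
$$f_{ij}(O,a)=\int_\Omega P_i(Ox-a)\,u_1u_j\,dx,\qquad 1\le j\le i\le d .$$
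The group $\Sigma=\{\pm1\}^d$ acts freely on $M$: its element $(\varepsilon_i)$ multiplies $a_i$ and the $i$-th row of $O$ by $\varepsilon_i$. The function $P_i$ is odd in the $i$-th variable and even in the others, so $f_{ij}$ is multiplied by $\varepsilon_i$. Thus $f$ is a continuous section of a vector bundle over $M/\Sigma$. The rank of this bundle is $d(d+1)/2=\dim M$.

Define a second section $g$ by
$$g_{i1}=-a_i,\qquad g_{ij}=O_{i,j-1}\quad(2\le j\le i).$$
It vanishes exactly when $a=0$ and $O$ is upper triangular, hence diagonal. These points form a single $\Sigma$-orbit. The zero is nondegenerate, because a skew-symmetric matrix is determined by its entries below the diagonal.

If $|a_i|>\sup_\Omega|x|$, then $f_{i1}$ and $g_{i1}$ both have the strict sign of $-a_i$. So the zeros of $(1-s)f+sg$, $0\le s\le1$, stay in a fixed compact set. By homotopy invariance, the mod 2 intersection number of $f$ with the zero section is $1$. Hence $f$ has a zero. ∎

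*Proof of the theorem.* Rescale so that $\lambda_1=\alpha$. Put $\gamma_i=\lambda_{i+1}-\alpha$ and $G=\sum_{i=1}^d\gamma_i$, so that (1) reads $G\le d\gamma$. Suppose that $G\ge d\gamma$. We show that then $G=d\gamma$ and $\Omega$ is a ball up to a set of capacity zero.

Set $\Gamma_i=d\gamma\,\gamma_i/G$, so that $\Gamma_i\le\gamma_i$. Since $d\le3$, inequality (2) gives $\gamma_i\le\gamma+R\gamma_1$ for $2\le i\le d$. Consequently
$$\big(1+(d-1)R\big)\gamma_1\ge G-(d-1)\gamma\ge \frac Gd ,$$
and so
$$\Gamma_i\ge\Gamma_1\ge\frac{\gamma}{1+(d-1)R}.$$
The right side is $2.514\ldots$ for $d=2$ and $2.027\ldots$ for $d=3$. Thus (9) holds.

Construct the functions $P_i$ from these $\Gamma_i$, and position $\Omega$ as in Lemma 4. Then $P_iu_1\in H_0^1(\Omega)$ is orthogonal to $u_1,\dots,u_i$. The variational principle and the equation for $u_1$ give
$$\gamma_i\int_\Omega P_i^2u_1^2\le\int_\Omega\big(|\nabla(P_iu_1)|^2-\alpha P_i^2u_1^2\big)=\int_\Omega u_1^2|\nabla P_i|^2 .$$
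Summing over $i$ and applying Proposition 3, we find
$$0\le\sum_i(\gamma_i-\Gamma_i)\int_\Omega P_i^2u_1^2\le\sum_i\int_\Omega u_1^2\big(|\nabla P_i|^2-\Gamma_iP_i^2\big)\le0 .$$
Each integral $\int_\Omega P_i^2u_1^2$ is positive. Hence $\gamma_i=\Gamma_i$ for all $i$, and $G=d\gamma$. This proves (1).

Equality also holds in (10), so $\Omega$ lies in the unit ball $B$. The zero extension of $u_1$ has Rayleigh quotient $\alpha$, so it is a first eigenfunction $\phi$ of $B$. Every $\eta\in C_c^\infty(B)$ then equals $(\eta/\phi)u_1$ and belongs to $H_0^1(\Omega)$. Thus $H_0^1(\Omega)=H_0^1(B)$, which means that $B\setminus\Omega$ has capacity zero.

Conversely, removing a set of capacity zero from a ball does not change its spectrum. ∎

## 5. Proof of Lemma 2

When two numerical values are listed, the first is for $d=2$ and the second is for $d=3$.

### 5.1. Bounds from the product formula

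By (3), $\widetilde Y'/\widetilde Y$ decreases on $[0,1]$ from $N/4$ to $\Lambda/(2N)-1$. Since $\ell=2(\widetilde V'/\widetilde V-\widetilde U'/\widetilde U)$, this gives
$$0<\frac{\beta}{d+2}-2-\frac d2\le\ell\le\frac{d+6}2-\frac\alpha d<1.22 .$$
It also gives $t\widetilde U^2\le(1-z)e^{3z/2}\le\frac23\sqrt e$. Finally, (3) shows that $zU'/U$ increases to $\alpha/(2d)$. Therefore
$$p\ge1,\qquad \ell^2\le1.5,\qquad t\widetilde U^2\le1.1,\qquad zq\le3.3 .\tag{16}$$

### 5.2. Taylor coefficients

Write $Y=\sum_ry_rz^r$. Then $y_0=0$, $y_1=1$, and (3) gives
$$y_{r+2}=\frac{2r+N}{2(r+2)}\,y_{r+1}-\frac{\Lambda\,y_r}{4(r+1)(r+2)} .$$
In the following table, the row $r=2$ is exact and the other entries have error less than $10^{-7}$.

| $r$ | $U$, $d=2$ | $V$, $d=2$ | $U$, $d=3$ | $V$, $d=3$ |
|---|---|---|---|---|
| 2 | 0.5 | 1 | 0.75 | 1.25 |
| 3 | 0.0923673 | 0.3882512 | 0.2137665 | 0.6170530 |
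| 4 | 0.0090339 | 0.0823768 | 0.0328331 | 0.1683844 |
| 5 | 0.0005499 | 0.0111232 | 0.0031774 | 0.0294884 |
| 6 | 0.0000229 | 0.0010444 | 0.0002122 | 0.0036141 |
| 7 | 0.0000007 | 0.0000723 | 0.0000104 | 0.0003283 |
| 8 | 0.0000000 | 0.0000038 | 0.0000004 | 0.0000230 |
| 9 | 0.0000000 | 0.0000002 | 0.0000000 | 0.0000013 |

By the product formula and Newton's inequalities, the $y_r$ with $r\ge1$ are positive and the ratios $y_{r+1}/y_r$ decrease. The table then shows that $y_{r+1}<y_r/10$ for all $r\ge6$.

We measure errors in the norm $\|\sum a_rz^r\|=\sum|a_r|$. This norm is submultiplicative and dominates the supremum on $[0,1]$. It does not increase under $\int_0^z$ or under exact division by a power of $z$.

Replacing $U$ and $V$ by the tabulated polynomials changes each of them by less than $10^{-6}$, and changes $U''$ by less than $3\cdot10^{-5}$. We have $\|U\|<2.1$, $\|V\|<3.1$ and $\|U''\|<3.3$. So the replacement changes $m$ and $\Xi$ by less than $2\cdot10^{-4}$. It preserves the relations $m=O(z^4)$ and $\Xi=O(z^3)$.

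Put $\widetilde m=m/z^4$ and $X_0=\Xi/z^3$. Multiplying out $U^2-tV^2$ and (4) gives the following coefficients of $z^r$.

| $r$ | $\widetilde m$, $d=2$ | $X_0$, $d=2$ | $\widetilde m$, $d=3$ | $X_0$, $d=3$ |
|---|---|---|---|---|
| 0 | 0.6582 | 0.1017 | 0.6934 | 0.1683 |
| 1 | 0.9457 | −0.1445 | 1.3035 | −0.1883 |
| 2 | 0.6222 | −0.2638 | 1.1200 | −0.5375 |
| 3 | 0.2517 | −0.1705 | 0.5912 | −0.4676 |
| 4 | 0.0709 | −0.0652 | 0.2171 | −0.2363 |
| 5 | 0.0149 | −0.0172 | 0.0595 | −0.0820 |
| 6 | 0.0024 | −0.0034 | 0.0127 | −0.0212 |
| 7 | 0.0003 | −0.0005 | 0.0022 | −0.0043 |
| 8 | 0.0000 | −0.0001 | 0.0003 | −0.0007 |

In each column, rounding contributes less than $5\cdot10^{-4}$ in norm. The finitely many omitted terms contribute less than $2\cdot10^{-4}$. If $m_*$ and $X_*$ denote the tabulated polynomials, we conclude that
$$|\widetilde m-m_*|<10^{-3},\qquad |X_0-X_*|<10^{-3}\qquad\text{on }[0,1].\tag{17}$$

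### 5.3. Lower bounds for the weight

Define
$$S=\begin{cases}0.81+0.58z+0.17z^2+0.03z^3,&d=2,\\ 0.83+0.78z+0.30z^2+0.07z^3,&d=3,\end{cases}$$
$$Q=\begin{cases}0.81+0.98z+0.53z^2+0.17z^3+0.03z^4,&d=2,\\ 0.83+1.40z+1.06z^2+0.48z^3+0.14z^4+0.02z^5,&d=3.\end{cases}$$
Both $m_*-10^{-3}-S^2$ and $\widetilde US-Q$ have nonnegative coefficients. Also, $\widetilde U$ is at most $1+0.5z+0.11z^2$, respectively $1+0.75z+0.26z^2$, so $S\ge0.8\,\widetilde U$. Since $w=z^2\widetilde m/\widetilde U^2$, we obtain
$$w\ge(0.8z)^2,\qquad \widetilde U\sqrt{\widetilde m}\ge Q .\tag{18}$$
In particular, $w>0$ for $z>0$.

### 5.4. Bounds for the correctors

Put $X=U^2\xi/z^3$. By (5) and (16),
$$\frac{\xi}{\sqrt w}=\frac{X}{\widetilde U\sqrt{\widetilde m}},\qquad X_0-0.275\,b\le X\le X_0 .\tag{19}$$
We use four more constants.

| $d$ | $\sigma$ | $\tau$ | $\rho$ | $\epsilon$ |
|---|---|---|---|---|
| 2 | 0.24 | 0.06 | 0.14 | 0.029 |
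| 3 | 0.36 | 0.14 | 0.226 | 0.036 |

We claim that
$$-\sigma z\le\frac{\xi+k\chi}{\sqrt w}\le\rho t\qquad\text{for }-K\le k<1 .\tag{20}$$
By (18), we have $0\le\chi/\sqrt w\le1.25\,\delta tz$.

*Upper bound.* The table for $X_0$, together with (17) and (19), gives $X\le0.103\,t$, respectively $X\le0.17\,t$. Also $Q\ge0.81$, respectively $Q\ge0.83$. The upper bound in (20) now follows from
$$\frac{0.103}{0.81}+\frac{1.25}{100}<0.14,\qquad \frac{0.17}{0.83}+\frac{1.25}{60}<0.226 .$$

*Lower bound.* By (17) and (19), $X\ge X_*-\epsilon$. The polynomial
$$10^4\big[X_*-\epsilon+(\sigma z-\tau t)Q\big]$$
has the following coefficients, in increasing powers of $z$:
$$d=2:\quad 241,\ 397,\ -16,\ -217,\ -160,\ -82,\ -34,\ -5,\ -1;$$
$$d=3:\quad 161,\ 307,\ 141,\ -48,\ -159,\ -148,\ -112,\ -43,\ -7 .$$
Each list has one sign change, and the sums are $123$ and $92$. By Descartes' rule of signs, both polynomials are positive on $[0,1]$.

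Thus $X\ge-(\sigma z-\tau t)Q$. By (18) and (19), $\xi/\sqrt w\ge-\max\{0,\sigma z-\tau t\}$. Since $1.25K\delta\le\tau\le\sigma$, we get
$$-\frac{\xi+k\chi}{\sqrt w}\le\max\{0,\sigma z-\tau t\}+\tau tz\le\sigma z .$$
This proves (20).

### 5.5. Conclusion

By (16),
$$\delta z^2-2(\chi'+q\chi)=\delta z\,(3z-4t-2tzq)\ge\delta(1-t)(3-13.6\,t).$$
Using (16) again, together with (20), we obtain
$$\Theta\ge L(t)-\max\{\sigma^2(1-t)^2,\ \rho^2t^2\},$$
where
$$L(t)=bc-\frac{3b^2}{2(1-b)}\,t+\delta(1-t)(3-13.6\,t).$$
For $t\ge0$, the two differences are bounded below by the following quadratics.

| $d$ | lower bound for $L-\sigma^2(1-t)^2$ | lower bound for $L-\rho^2t^2$ |
|---|---|---|
| 2 | $0.0224-0.0678\,t+0.0784\,t^2$ | $0.08-0.183\,t+0.1164\,t^2$ |
| 3 | $0.0079-0.0448\,t+0.0964\,t^2$ | $0.1375-0.304\,t+0.1749\,t^2$ |

All four have positive constant term and negative discriminant. Hence $\Theta>0$. This proves Lemma 2 and completes the proof of the theorem. ∎

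## References

[AB1] M. S. Ashbaugh and R. D. Benguria, A sharp bound for the ratio of the first two eigenvalues of Dirichlet Laplacians and extensions, *Ann. of Math.* 135 (1992), 601–628.

[AB2] M. S. Ashbaugh and R. D. Benguria, More bounds on eigenvalue ratios for Dirichlet Laplacians in $n$ dimensions, *SIAM J. Math. Anal.* 24 (1993), 1622–1651.

[AB3] M. S. Ashbaugh and R. D. Benguria, Isoperimetric bounds for higher eigenvalue ratios for the $n$-dimensional fixed membrane problem, *Proc. Roy. Soc. Edinburgh Sect. A* 123 (1993), 977–985.

[AB4] M. S. Ashbaugh and R. D. Benguria, Universal bounds for the low eigenvalues of Neumann Laplacians in $N$ dimensions, *SIAM J. Math. Anal.* 24 (1993), 557–570.

[As] M. S. Ashbaugh, Isoperimetric and universal inequalities for eigenvalues, arXiv:math/0008087.

[Br] J. J. A. M. Brands, Bounds for the ratios of the first three membrane eigenvalues, *Arch. Rational Mech. Anal.* 16 (1964), 265–268.

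[CQ] Q.-M. Cheng and X. Qi, Bounds for eigenvalue ratios of the Laplacian, arXiv:1104.5298.

[CZ] D. Chen and T. Zheng, Bounds for ratios of the membrane eigenvalues, *J. Differential Equations* 250 (2011), 1575–1590.

[DZ] G. Dai and L. Zhao, Local minimizers of higher Dirichlet eigenvalues, arXiv:2611.38627.

[HP] G. N. Hile and M. H. Protter, Inequalities for eigenvalues of the Laplacian, *Indiana Univ. Math. J.* 29 (1980), 523–538.

[HSZZ] L.-H. Huang, Z. Song, Y. Zhou and W. Zou, On the planar Payne–Pólya–Weinberger conjecture for ratios of consecutive Dirichlet eigenvalues, arXiv:2611.40467.

[LTZ] Y. Li, Q. Tang and H. Zhang, The Ashbaugh–Benguria reciprocal-gap conjecture for Dirichlet eigenvalues, arXiv:2607.01135.

[Ma] P. Marcellini, Bounds for the third membrane eigenvalue, *J. Differential Equations* 37 (1980), 438–443.

[MSZ] J. Mao, H.-J. Sun and L. Zeng, Estimates for ratios of low-order eigenvalues of the Laplacian with Muckenhoupt weights on Euclidean domains, arXiv:2611.02701.

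[PPW] L. E. Payne, G. Pólya and H. F. Weinberger, On the ratio of consecutive eigenvalues, *J. Math. and Phys.* 35 (1956), 289–298.

[SZ] Z. Song and R. Zhang, A sharp isoperimetric bound for the ratio of the fifth and fourth eigenvalues of Dirichlet Laplacian, arXiv:2610.31088.

[We] H. F. Weinberger, An isoperimetric inequality for the $N$-dimensional free membrane problem, *J. Rational Mech. Anal.* 5 (1956), 633–636.
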